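\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ch}{ch}

\title[Algebraic independence in the Chow ring]{On algebraic independence in the Chow ring of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

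\begin{abstract}
We study the polynomial relations satisfied by the points of a complex abelian variety under the Pontryagin product or, equivalently, by its homologically trivial divisors in the Chow ring. We prove that a Hodge generic family of abelian varieties of dimension $g$ carrying a relation of degree $k\le g$ between $r$ independent points has at most $kg-\binom{k-1}{2}+r-1$ moduli. The bound is sharp for $k=2$ and all $r\le g-2$.

It follows that on a very general abelian variety any collection of at most $g(g-2)/8$ linearly independent divisor classes is algebraically independent up to degree $g/2$. We also bound the dimension of the Voisin sets $V_k$, and we show that the symmetric theta divisors of a Jacobian lie in $V_g$.
\end{abstract}

\maketitle

\section{Introduction}

Bloch proved in \cite{Bl} that on a complex abelian variety $A$ of dimension $g$ the Pontryagin product of any $g+1$ zero-cycles of degree zero vanishes. Hence the series
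\[
 \gamma(x):=\sum_{j\ge 1}\frac{(-1)^{j-1}}{j}\,(\{x\}-\{0_A\})^{*j}
\]
is a finite sum, and it defines a linear map from $A_\Q:=A(\C)\otimes\Q$ to $CH_0(A)$. All our Chow groups have rational coefficients. The rational equivalence of zero-cycles on $A$ is completely described by the kernels of the maps
\[
 \mu_k:\Sym^k A_\Q\lra CH_0(A),\qquad x_1\cdots x_k\longmapsto \gamma(x_1)*\dots *\gamma(x_k),
\]
for $k\le g$. We call a non-zero element $F$ of $\Ker\mu_k$ a \emph{relation of degree $k$}. Its \emph{rank} is the least dimension of a subspace $M\subset A_\Q$ with $F\in\Sym^kM$, that is, the number of independent points that it involves.

Voisin \cite{Vo1} started the study of the relations of rank one. They correspond to the non-torsion points of the sets
\[
 V_k(A):=\{x\in A\mid (\{x\}-\{0_A\})^{*k}=0\}.
\]
She proved that $\dim V_k(A)\le k-1$, and that $V_k(A)$ is countable if $A$ is very general and $g\ge 2k-1$. Colombo, Naranjo and Pirola \cite{CNP} showed that, for $g\ge3$, the abelian varieties generated by a curve in $V_2$ depend on at most $2g-1$ moduli. Recently Voisin \cite{Vo2} proved that $V_2(A)$ consists of torsion points when $A$ is very general of dimension $g\ge4$, or a very general Jacobian of genus $4$. She conjectured the same for $V_k(A)$ when $A$ is very general and $g\ge 2k$.

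Here we deal with relations of arbitrary degree and rank. Let $\cA_g$ be the moduli space of abelian varieties with a polarization of fixed type. We say that $A$ is \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$, and that an irreducible subvariety of $\cA_g$ is Hodge generic if it contains such a point. The main theorem is the following.

\begin{thm}\label{main}
Let $1\le k\le g$ and $r\ge1$. Let $\cY\subset\cA_g$ be a Hodge generic irreducible subvariety such that, for very general $y\in\cY$, there is a relation of degree $k$ and rank at most $r$ on $A_y$. Then
\[
 \dim\cY\le kg-\binom{k-1}{2}+r-1 .
\]
\end{thm}

For $k=2$ the bound is $2g+r-1$, and it is attained for every $r\le g-2$ by a locus of Jacobians, see section 2. The point of the theorem is that each new point costs only one modulus, whatever the degree. On a very general abelian variety the rank can therefore be quadratic in $g$ while the degree is linear in $g$.

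\begin{thm}\label{general}
Let $A$ be a very general abelian variety of dimension $g$, and let $1\le k\le g$ and $r\ge 1$ satisfy
\begin{equation}\label{range}
 \binom{g-k+2}{2}\ge g+r .
\end{equation}
\begin{enumerate}
\item[a)] There is no relation of degree at most $k$ and rank at most $r$ on $A$. Thus, if $\Gamma\subset A$ is any free subgroup of rank $r$ and $I\subset\Q[\Gamma]$ is the augmentation ideal, then
\[
 I^{g+1}\subset\Ker\big(\Q[\Gamma]\lra CH_0(A)\big)\subset I^{k+1}.
\]
\item[b)] If $D_1,\dots,D_r\in CH^1(A)$ are linearly independent, then
\[
 P(D_1,\dots,D_r)\ne0\quad\text{in } CH^*(A)
\]
for every non-zero $P\in\Q[T_1,\dots,T_r]$ of degree at most $k$.
\end{enumerate}
\end{thm}

Condition (\ref{range}) holds if $k\le g+1-\sqrt{2(g+r)}$. It also holds if $k\le g/2$ and $r\le 1+g(g-2)/8$, so the case $r=1$ contains Voisin's conjecture. Some consequences for zero-cycles and for Jacobians are given in Corollaries (\ref{cycles}) and (\ref{jac}).

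In rank one we can also let the point move inside $A$.

\begin{thm}\label{voisin}
\begin{enumerate}
\item[a)] Let $1\le k\le g$, and let $\cY\subset\cA_g$ be irreducible and Hodge generic. Suppose that for very general $y\in\cY$ the set $V_k(A_y)$ contains a non-torsion point and has dimension at least $l\ge0$. Then
\[
 \dim\cY+l\le kg-\binom{k-1}{2}.
\]
In particular, if $A$ is very general, either $V_k(A)$ is the torsion subgroup or $\dim V_k(A)\le g-\binom{g-k+2}{2}$.
\item[b)] For every smooth curve $C$ of genus $g\ge2$, the symmetric theta divisors of $JC$ are contained in $V_g(JC)$. Hence $\dim V_g(JC)=g-1$.
\end{enumerate}
\end{thm}

Part b) gives $\dim V_3(JC)=2$ for a plane quartic, which answers the question left open in \cite[Section 2]{CNP}. Two limitations should be noted. Unlike the theorem of \cite{CNP}, our bounds require the family to be Hodge generic. Moreover, Theorem (\ref{general}) says nothing about the last $\sqrt{2g}$ or so degrees, and we do not know whether (\ref{range}) is optimal for large $g$.

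Section 2 contains the preliminaries and the constructions on Jacobians. In section 3 we restrict a family of relations to the loci along which $k$ holomorphic $1$-forms have constant periods, and there we obtain the vanishing of a $k$-form. This is an integrated version of the adjoint form method of \cite{CP} and \cite{CNP}, and it rests on the arguments of Mumford \cite{Mu} and Bloch--Srinivas \cite{BS}. The abelian integrals map each of these loci to a space of $k\times r$ matrices. By the theorem of Eagon and Northcott, the vanishing forces the image to be tangent, at every point, to a hyperplane defined by a matrix of rank one.

In section 4 we show that the contact loci of these hyperplanes are too large for the Ax--Schanuel theorem of Gao \cite{Ga1}. Theorems of Ax--Schanuel type were applied to the rank of the Betti map in \cite{ACZ} and \cite{Ga2}, and to $V_2$ in \cite{Vo2}, through an argument due to Baldi. The new ingredient here is the reduction of an arbitrary relation to a tangency of rank one, together with the study of its contact locus.

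\section{Preliminaries on the relations on an abelian variety}

\subsection{The Pontryagin product and the Chow ring}

We use the following facts from \cite{Be1} and \cite{Be2}. There is a decomposition
\[
 CH^j(A)=\bigoplus_{s\le j}CH^j_s(A),
\]
where the pull-back by the multiplication by $n$ acts on $CH^j_s(A)$ as $n^{2j-s}$. The intersection product respects both gradings. We have
\begin{equation}\label{exp}
 \{x\}=\sum_{s=0}^g\frac{\gamma(x)^{*s}}{s!},\qquad \gamma(x)^{*s}\in CH^g_s(A).
\end{equation}
Therefore $\sum n_i\{x_i\}=0$ if and only if $\mu_s(\sum n_ix_i^s)=0$ for $0\le s\le g$, where $\mu_0(1)=\{0_A\}$. Since $\gamma(x)$ and $\{x\}-\{0_A\}$ differ by a unit of the Pontryagin ring, $x\in V_k(A)$ if and only if $\mu_k(x^k)=0$. An isogeny induces isomorphisms on $A_\Q$ and on the Pontryagin ring, so it identifies the relations on its source and on its target.

Given $x=(x_1,\dots,x_r)\in A^r$ and $n\in\Z^r$, we put $n\cdot x=\sum n_ix_i$. For $F\in\Sym^k\Q^r$ we denote by $F(x)\in\Sym^kA_\Q$ its image under the map induced by $n\mapsto n\cdot x$.

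\begin{lem}\label{cycle}
Let $F\in\Sym^k\Q^r$ with $1\le k\le g$. There are rational numbers $c_n$, $n\in\Z^r$, almost all zero, such that $\sum c_nn^k=k!\,F$ and
\[
 \sum_n c_n\{n\cdot x\}=\mu_k(F(x))
\]
for every abelian variety $A$ of dimension $g$ and every $x\in A^r$.
\end{lem}

\begin{proof}
By linearity we may take $F=m^k$ with $m\in\Z^r$. Solve the Vandermonde system $\sum_{j=0}^g b_j\,j^s=k!\,\delta_{s,k}$, $0\le s\le g$. By (\ref{exp}), the cycle $\sum b_j\{jm\cdot x\}$ has the required properties.
\end{proof}

\begin{lem}\label{divisors}
Assume that $A$ has Picard number one, that $k\le g$, and that $A$ has no relation of degree at most $k$ and rank at most $r$. Then $r$ linearly independent classes in $CH^1(A)$ satisfy no non-trivial polynomial equation of degree at most $k$.
\end{lem}

\begin{proof}
Let $\theta$ be a symmetric ample class. The given classes lie in $\Q\theta\oplus M$ for some $M\subset\Pic^0(A)_\Q$ of dimension at most $r$. So it is enough to show that $\Sym^d(\Q\theta\oplus M)\to CH^d(A)$ is injective for $d\le k$.

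Suppose that $\sum_j\theta^{d-j}F_j$ maps to zero, where $F_j\in\Sym^jM$. The $j$-th term maps to $CH^d_j(A)$, so each term maps to zero. Multiplication by $\theta^{g-j}$ is an isomorphism $CH^j_j(A)\to CH^g_j(A)$ (see \cite{Ku}), hence $F_j$ vanishes in $CH^j(A)$. The Fourier transform is an isomorphism $CH^*(\hat A)\to CH^*(A)$ which carries the Pontryagin product to the intersection product, and $\gamma(y)$ to the divisor class $y\in\hat A=\Pic^0(A)$. Thus $\mu_j(F_j)=0$ on $\hat A$. As $\hat A$ is isogenous to $A$, we get $F_j=0$.
\end{proof}

\subsection{Relations on Jacobians}

We first see that Theorem (\ref{main}) is sharp in degree two.

\begin{prop}\label{sharp}
For $1\le r\le g-2$ there is a Hodge generic irreducible locus of Jacobians of dimension $2g+r-1$ whose very general member has a relation of degree $2$ and rank at most $r$. For $r=g-2$ it is the whole Jacobian locus.
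\end{prop}

\begin{proof}
Consider the curves with a map $f:C\to\PP^1$ of degree $r+2$ totally ramified at some point $p$. By \cite{Ar}, their closure in $\mathcal M_g$ is irreducible of dimension $2g+r-1$ and contains the hyperelliptic locus. Its image in $\cA_g$ is Hodge generic, because the very general hyperelliptic Jacobian is.

Let $C$ be very general in this locus, and let $2q_0+q_1+\dots+q_r$ be the fibre of $f$ through a ramification point $q_0\neq p$. The points $x_i=[q_i-p]\in JC$ satisfy
\[
 2\{x_0\}+\{x_1\}+\dots+\{x_r\}=(r+2)\{0\},\qquad 2x_0+x_1+\dots+x_r=0 .
\]
So $F=2x_0^2+x_1^2+\dots+x_r^2$ lies in $\Ker\mu_2$ and involves at most $r$ independent points. Being a sum of squares, $F$ is non-zero unless $x_0$ is torsion. In that case $C$ would be a cover of $\PP^1$ totally ramified at $p$ and at $q_0$. Such a cover has at most $2g$ further branch points, so these curves depend on at most $2g-1$ moduli, and $C$ is not among them.
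\end{proof}

The next proposition, together with the bound $\dim V_g\le g-1$ of \cite{Vo1}, gives Theorem (\ref{voisin}) b).

\begin{prop}\label{theta}
Let $\kappa$ be a theta characteristic on a smooth curve $C$ of genus $g\ge2$, and let $D=p_1+\dots+p_{g-1}$. Then $x=[D-\kappa]$ belongs to $V_g(JC)$.
\end{prop}

\begin{proof}
Put $J=JC$. The projection $\rho:CH^*(J)\to\bigoplus_jCH^j_j(J)$ is a ring homomorphism. Let $\mathcal P$ be the Poincar\'e bundle on $C\times J$, normalized at a point of $C$. Let $\ell=c_1(\mathcal P)$ and let $q:C\times J\to J$ be the projection. We compute the top Chern class of
\[
 \mathcal E=Rq_*\big(\mathcal P\otimes\kappa(D)\big)
\]
in two ways.

By the Grothendieck--Riemann--Roch theorem,
\[
 \ch(\mathcal E)=q_*(e^{\ell})+\sum_{i=1}^{g-1}e^{\ell_i},\qquad \ell_i=\ell|_{\{p_i\}\times J}\in CH^1_1(J).
\]
The multiplication by $n$ on $J$ pulls $\ell$ back to $n\ell$. Hence $q_*(\ell^{j+1})$ lies in $CH^j_{j-1}(J)$ and is killed by $\rho$. It follows that $\rho(c(\mathcal E))=\prod_{i=1}^{g-1}(1+\ell_i)$, and so $\rho(c_g(\mathcal E))=0$.

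On the other hand, $\mathcal E$ is represented by a map of vector bundles $E^0\to E^1$ whose ranks differ by $g-1$. This map fails to be surjective at $\alpha\in J$ exactly when $H^1(C,\alpha\otimes\kappa(D))\ne0$. As $\kappa(D)$ has degree $2g-2$, this happens only for $\alpha=-x$. The degeneracy locus thus has the expected codimension $g$, and the Porteous formula gives $(-1)^gc_g(\mathcal E)=m\{-x\}$ with $m>0$. Applying $\rho$ and using (\ref{exp}) we obtain $\gamma(x)^{*g}=0$.
\end{proof}

\section{Families of relations and isoperiodic loci}

We now start the proof of Theorem (\ref{main}). After adding a level structure, which does not affect the statements, we have a universal family $\fA\to\cA_g$. Its $r$-th fibre power $\fA^r$ parametrizes the pairs $(A,x)$ with $x\in A^r$. Let $\mathbb H_g$ be the Siegel upper half-space and let $\delta$ be the diagonal matrix of the polarization type. The universal covering of $\fA^r$ is
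\[
 u:\cX=\mathbb H_g\times\mathrm{Mat}_{g\times r}(\C)\lra\fA^r .
\]
It sends $(\tau,w)$ to $\C^g/(\delta\Z^g+\tau\Z^g)$, marked with the classes of the columns of $w$.

Fix $1\le k\le g$ and $F\in\Sym^k\Q^r$. By Lemma (\ref{cycle}), the set
\[
 R_F=\{(A,x)\in\fA^r\mid\mu_k(F(x))=0\}
\]
is the locus where a family of zero-cycles is rationally trivial. Hence it is a countable union of closed subvarieties.

Let $S\subset\fA^r$ be a smooth irreducible locally closed subvariety. By a \emph{chart} of $S$ we mean a non-empty connected Euclidean open subset $U\subset S$ with a holomorphic lifting $(\tau,w):U\to\cX$. Let $a$ be a constant $k\times g$ matrix of rank $k$. The linear map $\tau\mapsto a\tau$ on symmetric matrices has kernel $\Sym^2(\Ker a)$, so its rank is
\[
 c:=kg-\binom k2 .
\]

\begin{defn}
A connected complex submanifold $L$ of a chart is \emph{isoperiodic} (with respect to $a$) if $a\tau$ is constant on $L$.
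\end{defn}

On such an $L$ we consider the matrix of abelian integrals
\[
 z=aw:L\lra\mathrm{Mat}_{k\times r}(\C).
\]
We identify $\C^r\otimes\C^k$ with the dual of the target by $\langle m\otimes e,z\rangle={}^te\,z\,m$. The codifferential of $z$ at $s\in L$ is then a linear map
\[
 \varphi_s:\C^r\otimes\C^k\lra T_s^*L .
\]
Let $e_1,\dots,e_k$ be the standard basis of $\C^k$. Any linear map $\varphi:\C^r\otimes\C^k\to N$ induces a linear map
\[
 \varphi^{(k)}:\Sym^k\C^r\lra\textstyle\bigwedge^kN,\qquad m^k\longmapsto\varphi(m\otimes e_1)\wedge\dots\wedge\varphi(m\otimes e_k),
\]
since the last expression is a homogeneous polynomial of degree $k$ in $m$.

\begin{prop}\label{vanishing}
Assume that $S\subset R_F$. There is a dense Zariski open subset $S^0\subset S$ such that, for every $a$ and every isoperiodic $L$ in a chart of $S^0$, we have $\varphi_s^{(k)}(F)=0$ for all $s\in L$.
\end{prop}

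\begin{proof}
Let $\pi:\fA_S\to S$ be the induced family of abelian varieties, with its sections $\sigma_n(A,x)=n\cdot x$. Take the numbers $c_n$ of Lemma (\ref{cycle}) and put $\cZ=\sum c_n\,\sigma_n(S)$. This cycle is rationally trivial on every fibre. By \cite{BS} (see also \cite[Section 2]{Vo2}) it is rationally trivial over a dense Zariski open set $S^0$, and so its class in $H^g(\fA_{S^0},\Omega^g)$ is zero.

The submanifold $\fA_L=\pi^{-1}(L)$ is transverse to the sections. So this class restricts to the Dolbeault class of $\cZ_L=\sum c_n\,\sigma_n(L)$, and we can write $\cZ_L=\bar\partial T$ for a current $T$ of type $(g,g-1)$ on $\fA_L$. For every holomorphic $k$-form $\Omega$ on $\fA_L$ we get
\begin{equation}\label{mumford}
 \sum_nc_n\,\sigma_n^*\Omega=\pi_*(\cZ_L\wedge\Omega)=\bar\partial\,\pi_*(T\wedge\Omega)=0 .
\end{equation}
The last equality holds because $T\wedge\Omega$ has type $(g+k,g-1)$ and $\pi_*$ lowers the type by $(g,g)$.

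Now $\fA_L$ is the quotient of $L\times\C^g$ by the maps $(s,v)\mapsto(s,v+\delta p+\tau(s)p')$, with $p,p'\in\Z^g$. Since $a\tau$ is constant on $L$, they change $av$ by constants. If $a_1,\dots,a_k$ are the rows of $a$, the form
\[
 \Omega=d(a_1v)\wedge\dots\wedge d(a_kv)
\]
therefore descends to $\fA_L$. The section $\sigma_n$ lifts to $v=wn$, so the value of $\sigma_n^*\Omega$ at $s$ is $\varphi_s^{(k)}(n^k)$. As $\sum c_nn^k=k!\,F$, the statement follows from (\ref{mumford}).
\end{proof}

The next lemma turns this vanishing into a condition which no longer involves $F$. It is a classical property of the matrices called $1$-generic in \cite{Ei}.

\begin{lem}\label{minors}
Let $N$ be a finite dimensional vector space and let $\varphi:\C^r\otimes\C^k\to N$ be a linear map such that $\varphi(m\otimes e)\ne0$ whenever $m\neq0$ and $e\ne0$. Then $\varphi^{(k)}$ is injective.
\end{lem}

\begin{proof}
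By hypothesis $\varphi$ defines a finite morphism $\PP^{r-1}\times\PP^{k-1}\to\PP(N)$. Its image has dimension $r+k-2$, so it misses a general linear subspace of codimension $r+k-1$. Dividing $N$ by this subspace, we may assume that $N=\C^{r+k-1}$.

Then $\varphi$ is a $k\times(r+k-1)$ matrix of linear forms in $r$ variables, which has rank $k$ outside the origin. The ideal of its maximal minors has codimension $r=(r+k-1)-k+1$. By \cite{EN} this ideal is resolved by the Eagon--Northcott complex. The resolution is minimal, since its differentials have entries of positive degree. Hence the $\binom{r+k-1}{k}$ minors are linearly independent. Their number is the dimension of the space of forms of degree $k$ in $r$ variables, so they span this space. The minors are the images of the standard basis under the transpose of $\varphi^{(k)}$, which is therefore surjective.
\end{proof}

So, if $F\neq0$ and $S\subset R_F$, then $\varphi_s$ kills a non-zero decomposable tensor at every point of every isoperiodic $L$ in a chart of $S^0$. The next section shows that this is impossible when $S$ has many moduli.

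\section{The geometry of the contact loci and end of the proof}

\subsection{Linear sections}

\begin{defn}
A point $(A,x)\in\fA^r$ is \emph{free} if $A$ is Hodge generic and $x_1,\dots,x_r$ are linearly independent in $A_\Q$.
\end{defn}

The points which are not free form a countable union of closed subvarieties. Thus, if an irreducible subvariety or a connected complex submanifold of $\fA^r$ contains one free point, its free points are dense in the Euclidean topology.

The space $\cX$ is open in the vector space of the pairs $(\tau,w)$ with $\tau$ symmetric, and this gives it an algebraic structure. An irreducible subvariety of $\fA^r$ is \emph{bi-algebraic} if the components of its preimage in $\cX$ are algebraic. We need the two following results of Gao. They are stated for universal abelian varieties, and they apply to $\fA^r$, which is the pull-back of the universal family by the diagonal map $\cA_g\to\cA_{gr}$.

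\begin{thm}\label{gao}
\begin{enumerate}
\item[a)] {\rm(\cite[Theorem 1.1]{Ga1})} Let $G$ be an irreducible analytic subvariety of the graph of $u$. Let $Y$ be the smallest bi-algebraic subvariety of $\fA^r$ containing the projection of $G$. Then the Zariski closure of $G$ in $\cX\times\fA^r$ has dimension at least $\dim G+\dim Y$.
\item[b)] {\rm(See \cite[Section 5]{Ga2})} The image $B\subset\cA_g$ of a bi-algebraic subvariety $Y$ is weakly special. Up to a finite covering of $B$, the variety $Y$ is the translate of an abelian subscheme of $\fA^r|_B$ by a torsion section and by a constant section of its constant part.
\end{enumerate}
\end{thm}

\begin{cor}\label{typical}
Let $K$ be a connected complex submanifold of a chart of $S$. Assume that $K$ contains a free point and that $\tau$ is not constant on $K$. If $(\tau,w)$ maps $K$ into an affine linear subspace of codimension $\nu$, then
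\[
 \dim K\le\dim S-\nu .
\]
\end{cor}

\begin{proof}
Let $\Lambda$ be the affine subspace, and let $G$ be an irreducible component of the intersection of the graph of $u$ with $\Lambda\times\overline S$ which contains the lifting of $K$. Let $Y$ and $B$ be as in Theorem (\ref{gao}), and let $(A,x)\in K$ be free.

The weakly special subvariety $B$ contains the Hodge generic point $A$, so it is the image of an orbit of a normal subgroup of $\mathrm{GSp}_{2g}$. Since it is not a point, $B=\cA_g$, and there is no constant part. Hence the fibre of $Y$ over $A$ is a finite union of torsion translates of abelian subvarieties of $A^r$. We have $\mathrm{End}(A)=\Z$ and the $x_i$ are independent, so $x$ lies on no proper such translate. Therefore $Y=\fA^r$, and Theorem (\ref{gao}) a) gives
\[
 (\dim\cX-\nu)+\dim S\ \ge\ \dim K+\dim\cX .\qedhere
\]
\end{proof}

\subsection{Tangent hyperplanes of rank one}

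The decomposable tensor given by Lemma (\ref{minors}) depends on the point $s$, whereas Corollary (\ref{typical}) requires constant linear equations. We pass from one to the other by the computation used in the classical proof of the biduality theorem.

\begin{prop}\label{contact}
Assume that $S$ contains a free point, that $S\to\cA_g$ is unramified, and that $\dim S\ge c+r+k-1$. Then there are an isoperiodic $L$ and a point $s\in L$ such that $\varphi_s(m\otimes e)\ne0$ for all $m\ne0$ and $e\ne0$.
\end{prop}

\begin{proof}
Fix $a$, and choose a chart on which $\tau$ is injective and the map $a\tau$ has constant rank. Let $L$ be the connected component through a free point of a fibre of $a\tau$. It is isoperiodic, and
\begin{equation}\label{dimL}
 \dim L\ge\dim S-c\ge r+k-1 .
\end{equation}
Let $\Sigma\subset\PP(\C^r\otimes\C^k)$ be the Segre variety, of dimension $r+k-2$. Suppose that no point of $L$ has the stated property. Then the analytic set
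\[
 \{(s,[\lambda])\in L\times\Sigma\mid\varphi_s(\lambda)=0\}
\]
surjects onto $L$. By Sard's theorem it has a holomorphic section over a non-empty open subset $L'\subset L$. Let $\psi:L'\to\Sigma$ be the resulting map.

After shrinking $L'$, we may assume that $\psi$ is a submersion with connected fibres onto a submanifold $H\subset\Sigma$ of some dimension $q\le r+k-2$. We may also assume that $H$ has coordinates $t=(t_1,\dots,t_q)$ and a holomorphic lifting $\lambda:H\to(\C^r\otimes\C^k)\setminus\{0\}$. Since $H$ is a submanifold of the projective space, the $q+1$ vectors
\begin{equation}\label{vectors}
 \lambda(t),\ \frac{\partial\lambda}{\partial t_1}(t),\ \dots,\ \frac{\partial\lambda}{\partial t_q}(t)
\end{equation}
are linearly independent for every $t$.

We regard the $t_i$ and $\lambda$ as functions on $L'$, and we put $h=\langle\lambda,z\rangle$. By construction $\langle\lambda,dz\rangle=0$, so
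\[
 dh=\sum_{i=1}^q\Big\langle\frac{\partial\lambda}{\partial t_i},z\Big\rangle\,dt_i .
\]
This shows first that $h$ is a function of $t$ alone. It then shows that $\langle\partial\lambda/\partial t_i,z\rangle=\partial h/\partial t_i$ is a function of $t$ alone as well. Hence, on the fibre $\psi^{-1}(t)$, all the linear forms (\ref{vectors}) take constant values on $z=aw$.

The free points are dense in $L$, so we can choose a fibre $K$ of $\psi$ which contains one. By (\ref{dimL}) we have $\dim K=\dim L-q\ge1$, and therefore $\tau$ is not constant on $K$. Along $K$ the matrix $\tau$ satisfies $c$ independent affine linear equations. The matrix $w$ satisfies $q+1$ more, which are independent because $w\mapsto aw$ is surjective. Corollary (\ref{typical}) gives
\[
 \dim L-q\le\dim S-(c+q+1),
\]
which contradicts the first inequality of (\ref{dimL}).
\end{proof}

\vskip 2mm
\noindent\textbf{End of the proof of Theorem (\ref{main}).}
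The space $A_\Q$ has infinite dimension. So a relation of rank at most $r$ can be written as $F(x)$, with $0\ne F\in\Sym^k\Q^r$ and $x_1,\dots,x_r$ independent. There are countably many $F$, and each $R_F$ is a countable union of subvarieties. Hence, for some $F\ne0$, there is an irreducible subvariety of $R_F$ which dominates $\cY$ and contains a free point. We choose a free point at which its map to $\cY$ is a smooth morphism of smooth varieties, and we cut with general hyperplanes through this point. This gives a smooth irreducible $S\subset R_F$, \'etale over $\cY$ and containing a free point. We replace $S$ by the open set $S^0$ of Proposition (\ref{vanishing}).

Suppose that $\dim\cY\ge c+r+k-1$, and take $L$ and $s$ as in Proposition (\ref{contact}). By Lemma (\ref{minors}) the map $\varphi_s^{(k)}$ is injective, while by Proposition (\ref{vanishing}) it kills $F$. This is a contradiction, so
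\[
 \dim\cY\le c+r+k-2=kg-\binom{k-1}{2}+r-1 .
\]
\qed

\vskip 2mm
\noindent\textbf{Proof of Theorem (\ref{general}).}
Condition (\ref{range}) is equivalent to
\[
 \frac{g(g+1)}2>kg-\binom{k-1}{2}+r-1,
\]
and it remains true when $k$ decreases. Let $F\in\Sym^j\Q^r$ be non-zero, with $1\le j\le k$. By Theorem (\ref{main}), no irreducible subvariety of $R_F$ containing a free point dominates $\cA_g$. This proves the first assertion of a).

The map $x\mapsto\sum_{s\le k}x^s/s!$ identifies $\Q[\Gamma]/I^{k+1}$ with $\bigoplus_{s\le k}\Sym^s\Gamma_\Q$. By (\ref{exp}) and the first assertion, the kernel of $\Q[\Gamma]\to CH_0(A)$ maps to zero in this quotient. The kernel contains $I^{g+1}$ by Bloch's theorem. Part b) follows from Lemma (\ref{divisors}).
\qed

\vskip 2mm
\noindent\textbf{Proof of Theorem (\ref{voisin}) a).}
Take $r=1$ and let $F$ generate $\Sym^k\Q$. By countability there is a smooth irreducible $S\subset R_F$ which contains a free point and is smooth over $\cY$, with fibres of dimension at least $l$. By \cite{Vo1} these fibres have dimension at most $k-1$. We replace $S$ by $S^0$.

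Choose $a$ injective on the tangent space to a fibre at one point. On a small chart around that point, $aw$ is then an immersion on each fibre of $S\to\cY$. Pass to a smaller chart on which the map $\Psi=(a\tau,aw)$, with values in $\C^c\times\C^k$, has constant rank. If $\Psi$ were a submersion, the $k$ components of $z=aw$ would have independent differentials on the fibres of $a\tau$, against Proposition (\ref{vanishing}).

So the connected component $K$ through a free point of a fibre of $\Psi$ has $\dim K>\dim S-c-k$. By Corollary (\ref{typical}), $\tau$ is constant on $K$. Then $aw$ is both constant and an immersion on $K$, so $K$ is a point. We conclude that
\[
 \dim\cY+l\le\dim S\le c+k-1=kg-\binom{k-1}{2}.
\]
For $\cY=\cA_g$ this reads $l\le g-\binom{g-k+2}{2}$.
\qed

\subsection{Some consequences}

\begin{cor}\label{cycles}
Let $A$ be a very general abelian variety of dimension $g\ge4$.
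\begin{enumerate}
\item[a)] If $d\le g+2-2\sqrt g$, any $d$ points of $A$ which are distinct modulo torsion are linearly independent in $CH_0(A)$.
\item[b)] Let $d\le1+g(g-3)/4$. If $\sum_{i=1}^d\{x_i\}=\sum_{i=1}^d\{y_i\}$ in $CH_0(A)$, then the $y_i$ lie in the affine span of the $x_i$ in $A_\Q$. In particular, the rational equivalence orbits of degree $d$ are countable, and every curve in $A$ has gonality greater than $d$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $d\ge2$.

a) Suppose that $\sum n_i\{x_i\}=0$, and translate so that $x_1=0$. Condition (\ref{range}) holds for $k=r=d-1$, because $\binom{g-d+3}{2}\ge 2g$. Hence $\sum n_ix_i^j=0$ in $\Sym^jA_\Q$ for $0\le j\le d-1$. Applying a linear form on $A_\Q$ which separates the $x_i$, we get a Vandermonde system. So all the $n_i$ vanish.

b) Translate so that $\sum x_i=0$. Then $\sum y_i=0$ in $A_\Q$, and $\sum x_i^2-\sum y_i^2$ is an element of $\Ker\mu_2$ involving at most $2d-2\le\binom g2-g$ independent points. By Theorem (\ref{general}) it is zero. If a linear form $f:A_\Q\to\Q$ vanishes on the $x_i$, it follows that $\sum f(y_i)^2=0$, so $f$ vanishes on the $y_i$. The last assertion holds because the fibres of a map from a curve to $\PP^1$ are rationally equivalent.
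\end{proof}

By Bloch's theorem the $g+2$ points $0,x,\dots,(g+1)x$ are always dependent, so a) is asymptotically optimal. The bounds of \cite{Vo1} and \cite{Ma} for orbits and gonality are at most linear in $g$.

\begin{cor}\label{jac}
On the Jacobian of a very general curve of genus $g\ge3$, the least rank of a relation of degree $2$ is exactly $g-2$.
\end{cor}

\begin{proof}
Theorem (\ref{main}) gives $3g-3\le 2g+r-1$, and Proposition (\ref{sharp}) gives a relation of rank at most $g-2$.
\end{proof}

In particular, for every $g\ge4$, a class $D\in\Pic^0$ of a very general Jacobian with $D^2=0$ is torsion, as expected in \cite{Vo2}.

\begin{rem}
Let $A$ be any Hodge generic abelian variety with a relation of degree $k\le g$ and rank $r$. Its conjugates under $\mathrm{Aut}(\C/\overline\Q)$ have such relations too, and they are the very general points of the smallest subvariety of $\cA_g$ defined over $\overline\Q$ which contains $A$. So Theorem (\ref{main}) says that $A$ can be defined over a field of transcendence degree at most $kg-\binom{k-1}{2}+r-1$. In the opposite direction, the Bloch--Beilinson conjectures predict that points and abelian varieties defined over $\overline\Q$ satisfy all the relations of degree at least two.
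\end{rem}

\end{document}
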